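\documentclass{amsart}
\usepackage{amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathcal B}
\newcommand{\J}{\mathcal J}
\newcommand{\Q}{\mathcal Q}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\ov}{\overline}
\newcommand{\un}{\underline}

\begin{document}

\title{Contact between phases in the thin Bernoulli problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a multiphase Bernoulli problem for the fractional Laplacian $(-\Delta)^s$, $0<s<1$, in which nonnegative densities have disjoint supports and each pays for the measure of its support. We prove that local minimizers are $C^{0,s}$ and that no three phases meet. A viscosity argument then shows that, in every dimension, both free boundaries are $C^{1,1/2}$ near each point where two phases touch, branch points included. This is the nonlocal counterpart of a theorem of De Philippis, Spolaor and Velichkov.
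\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the free boundaries of several competing phases driven by a fractional diffusion. Fix $n,N\ge2$, $s\in(0,1)$, $a=1-2s$ and weights $\lambda_1,\dots,\lambda_N>0$. We write $X=(x,y)\in\R^n\times\R$, we call $\{y=0\}$ the \emph{thin space}, and we denote by $\B$ the intersection of a ball $B\subset\R^{n+1}$ with it. Consider the functional
\begin{equation}\label{J}
\J(G,B)=\sum_{i=1}^N\left(\int_B|y|^a|\nabla g_i|^2\,dX+c_s\lambda_i^2\,\mathcal L_n(\B\cap\{g_i>0\})\right),
\end{equation}
where $c_s>0$ is the normalizing constant in \eqref{cs}. A vector $G=(g_1,\dots,g_N)\in H^1(B_1;|y|^a)$ is \emph{admissible} if its components are nonnegative and even in $y$, and $g_ig_j=0$ a.e. on $\B_1$ for $i\ne j$. It is a \emph{local minimizer} if it minimizes $\J(\cdot,B_1)$ among admissible vectors that agree with it near $\p B_1$. Minimizers with given admissible boundary values exist by the direct method.

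The free boundaries are the sets $F(g_i)=\B_1\cap\p_{\R^n}\{g_i(\cdot,0)>0\}$. Where $F(g_i)$ is smooth, with inner normal $\nu_i$, set $\alpha_i=\lim_{t\to0^+}t^{-s}g_i(x+t\nu_i,0)$. With $L_a=\operatorname{div}(|y|^a\nabla)$, the Euler--Lagrange system is
\begin{equation}\label{EL}
\begin{cases}
L_ag_i=0&\text{in }B_1\setminus\{y=0,\ g_i=0\},\\
\alpha_i=\lambda_i&\text{on }F(g_i)\setminus\bigcup_{j\ne i}F(g_j),\\
\alpha_i^2-\lambda_i^2=\alpha_j^2-\lambda_j^2\ge0&\text{on }F(g_i)\cap F(g_j).
\end{cases}
\end{equation}
Points of $F(g_i)\cap F(g_j)$ are called \emph{two-phase points}. Those at which the two free boundaries separate are called \emph{branch points}.

For a single phase, \eqref{J} was introduced by Caffarelli, Roquejoffre and Sire \cite{CRS} as a nonlocal version of the problem of Alt and Caffarelli \cite{AC}. Flat free boundaries are $C^{1,\gamma}$ by \cite{DR,DSS}, and the singular set has dimension at most $n-3$ by \cite{DS,EKPSS}. For $s=1/2$, De Silva and Tortone \cite{DTo} treated vector-valued functions with one common free boundary. When the two phases are the positive and negative parts of one function, they never touch \cite{AP,Al}. In \eqref{J} the constraint acts only on the thin space, and contact does occur (Remark \ref{contact}).

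If all the weights vanish, we recover the segregated configurations of \cite{TVZ,TZ}. For $s=1/2$, De Silva and Terracini \cite{DTe} proved that their interface is $C^{1,\gamma}$ outside a set of dimension $n-2$. Near a regular point of that interface the two phases share one boundary, so branching does not arise.

For the classical Laplacian, the two-phase problem goes back to Alt, Caffarelli and Friedman \cite{ACF}, and a multiphase version was studied in \cite{BV}. The regularity at branch points was settled much later by De Philippis, Spolaor and Velichkov \cite{DPSV}, who proved that both free boundaries are $C^{1,\gamma}$ for some $\gamma>0$. Siclari and Velichkov \cite{SV} recently extended this to vector-valued phases. The exponent $1/2$ was reached in related local problems in \cite{CLS,FV}. To our knowledge, the corresponding question for a nonlocal diffusion has remained open, even for $s=1/2$ and $n=N=2$.

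\subsection{Main results and plan of the paper}
We answer this question for all $s$, $n$, $N$ and all positive weights.

\begin{thm}\label{main}
Let $G$ be a local minimizer of \eqref{J} in $B_1$. Then $G\in C^{0,s}_{\rm loc}(B_1)$, and the following hold.
\begin{enumerate}
\item[1.] No point belongs to three different free boundaries.
\item[2.] Near every point of $F(g_i)\cap F(g_j)$, $i\ne j$, both $F(g_i)$ and $F(g_j)$ are $C^{1,1/2}$ graphs. There $\alpha_i$ and $\alpha_j$ are $C^{0,1/2}$, and \eqref{EL} holds pointwise.
\item[3.] For some $\gamma>0$, each $F(g_i)$ is a $C^{1,\gamma}$ hypersurface outside a relatively closed set of Hausdorff dimension at most $n-3$, which contains no two-phase point. This set is empty if $n=2$ and discrete if $n=3$.
\end{enumerate}
\end{thm}

The heart of the matter is part 2. It follows from a statement about viscosity solutions (Definition \ref{visc}), in which $U$ is the half-plane solution \eqref{U}.

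\begin{thm}\label{flatthm}
There is $\bar\eps>0$, depending only on $n$, $s$ and $\lambda_1/\lambda_2$, with the following property. Let $(g_1,g_2)$ be a viscosity solution to \eqref{EL} in $B_1$ with $0\in F(g_1)\cap F(g_2)$. Suppose that for some $\tau\ge0$
\begin{align*}
U(x_n-\bar\eps,y)&\le (\lambda_1^2+\tau)^{-1/2}g_1\le U(x_n+\bar\eps,y),\\
U(-x_n-\bar\eps,y)&\le (\lambda_2^2+\tau)^{-1/2}g_2\le U(-x_n+\bar\eps,y)
\end{align*}
in $B_1$. Then, near the origin, $F(g_1)$ and $F(g_2)$ are $C^{1,1/2}$ graphs, $\alpha_1$ and $\alpha_2$ are $C^{0,1/2}$, and \eqref{EL} holds pointwise.
\end{thm}

\begin{rem}
By the extension of \cite{CS}, Theorem \ref{main} applies inside an open set $\Omega\subset\R^n$ to the minimizers of
$$\sum_{i=1}^N\left(\iint_{\R^{2n}}\frac{|u_i(x)-u_i(z)|^2}{|x-z|^{n+2s}}\,dx\,dz+\Lambda_i\,\mathcal L_n(\Omega\cap\{u_i>0\})\right),\qquad\Lambda_i>0,$$
among nonnegative functions with $u_iu_j=0$ for $i\neq j$ and prescribed values outside $\Omega$. The exponent $1/2$ in part 2 is the optimal one for the Signorini problem, which appears in the linearization. We do not construct a minimizer showing that it cannot be improved.
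\end{rem}

As in \cite{DPSV}, the linearized problem at a branch point is a two-membrane problem. Two ingredients of that paper are replaced here. First, we use no formula of Alt--Caffarelli--Friedman type. We allow the amplitude of the blow-ups to diverge, and we prove Theorem \ref{flatthm} uniformly in $\tau$. Second, we use no Harnack inequality at the free boundary. We take relaxed limits in the sense of Barles and Perthame \cite{BP} and show that they coincide by a comparison principle.

Section \ref{s2} contains a Weiss formula and the classification of the homogeneous minimizers that we need. Continuity and non-degeneracy are proved in Section \ref{s3}, and blow-ups are studied in Section \ref{s4}. In Section \ref{s5} we pass to viscosity solutions. The linearized problem is derived in Section \ref{s6}. It yields the improvement of flatness, and $C^{1,\beta}$ regularity for all $\beta<1/2$, in Section \ref{s7}. The endpoint exponent is reached in Section \ref{s8}.

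\subsection{Notation}
All functions of $X$ are even in $y$, and $L^2$ and $H^1$ norms in $\R^{n+1}$ carry the weight $|y|^a$. We say \emph{$a$-harmonic} for $L_ag=0$, and reserve \emph{harmonic} for the Laplacian. Constants are \emph{universal} if they depend only on $n,s,N$ and the weights. In Sections \ref{s6} and \ref{s7} they depend on the weights only through $\lambda_1/\lambda_2$.

We use the Harnack, boundary Harnack and maximum principles for $L_a$ \cite{FKS,FKJ}, and the following fact from \cite{STV1,STV2}.
\begin{itemize}
\item[(R)] If $g$ is $a$-harmonic in $B_1$, then $g$ is smooth. If $g$ is $a$-harmonic in $B_1\setminus\B_1$ and vanishes on $\B_1$, then $g/|y|^{2s}$ is smooth. In both cases the $C^k(B_{1/2})$ norms are bounded by $C_k\|g\|_{L^2(B_1)}$.
\end{itemize}

We write $x=(x',x_n)$ and $(x_n,y)=(r\cos\theta,r\sin\theta)$, and set $L=\{r=0\}$, $P=\{y=0,\ x_n\le0\}$. Let
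\begin{equation}\label{U}
U(t,y)=\Big(\frac{|(t,y)|+t}2\Big)^s,\qquad U(X)=U(x_n,y),\qquad U^\nu(X)=U(x\cdot\nu,y).
\end{equation}
Then $U(t,0)=t_+^s$ and $U_n:=\p_{x_n}U=sU/r$. The function $U$ is $a$-harmonic off $P$, and $L_aU$ is the measure $c|x_n|^{-s}dx$ on $P$, with $c>0$. Direct computation gives, for $b\in\R$ and $|E|\le r/2$,
\begin{gather}
e^{sb}\,U(t,y)=U\big(t\cosh b+|(t,y)|\sinh b,\ y\big),\label{boost}\\
U(x_n+E,y)-U(x_n,y)=U_n\,\big(E+O(E^2/r)\big).\label{taylor}
\end{gather}
For \eqref{taylor}, use $|\p_{x_n}\log U_n|\le2/r$. Finally,
\begin{equation}\label{cs}
c_s=\int_{\{t^2+y^2=1\}}|y|^a|\nabla U(t,y)|^2\,d\mathcal H^1.
\end{equation}

For $X_0$ in the thin space, the rescaling $G_{X_0,\rho}(X)=\rho^{-s}G(X_0+\rho X)$ preserves minimality and the weights. Dividing $G$ by a constant divides the weights by the same constant. A \emph{global minimizer} is a local minimizer in every $B_R$.

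\section{Weiss formula and homogeneous minimizers}\label{s2}

In this section and in Subsection \ref{s31} the weights are allowed to vanish.

Let $G$ be a local minimizer and $\varphi$ a test function. The positivity set of $g_i$ on the thin space does not grow if we replace $g_i$ by any of the following: $|g_i+t\varphi|$, with $\varphi$ supported in $\{y\ne0\}$; $(g_i-t\varphi)^+$, with $t,\varphi\ge0$; or $(1+t\varphi)g_i$. Hence $g_i$ is $a$-harmonic in $\{y\neq0\}$, $L_ag_i\ge0$ in $B_1$, and for $X_0\in\B_1$ and a.e. $\rho$
\begin{equation}\label{outer}
\int_{B_\rho(X_0)}|y|^a|\nabla g_i|^2=\int_{\p B_\rho(X_0)}|y|^ag_i\,\p_\rho g_i.
\end{equation}
Using $|g_i+t\varphi|$ for general $\varphi$, we also see the following. If the other components vanish on a thin ball, and either $\lambda_i=0$ or $g_i>0$ a.e. there, then $g_i$ is $a$-harmonic across that ball.

Define
\begin{gather*}
D(\rho)=\frac1{\rho^n}\int_{B_\rho(X_0)}|y|^a|\nabla G|^2,\qquad H(\rho)=\frac1{\rho^{n+1}}\int_{\p B_\rho(X_0)}|y|^a|G|^2,\\
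M(\rho)=\frac{c_s}{\rho^n}\sum_i\lambda_i^2\mathcal L_n(\B_\rho(X_0)\cap\{g_i>0\}),\qquad W=D+M-sH.
\end{gather*}
Note that $0\le M\le C\max\lambda_i^2$. The monotonicity of $W$ follows \cite{W,Al}, and the frequency below is in the spirit of \cite{VW}.

\begin{prop}\label{weiss}
For a.e. $\rho$ we have $\rho H'=2(D-sH)=2(W-M)$ and
\begin{equation}\label{Wprime}
W'=\frac2{\rho^n}\int_{\p B_\rho(X_0)}|y|^a\Big|\p_\rho G-\frac s\rho G\Big|^2\ge\frac{2(D-sH)^2}{\rho H},
\end{equation}
the inequality holding where $H>0$. If $W(\rho_0)<0$, then $H(\rho)\to\infty$ as $\rho\to0$, and $\mathcal N=(D+M)/H$ is nondecreasing and smaller than $s$ on $(0,\rho_0]$.
\end{prop}

\begin{proof}
The formula for $H'$ follows from \eqref{outer}. The flow of the field $\varphi(|X-X_0|)(X-X_0)$ preserves admissibility. Differentiating $\J$ along it and letting $\varphi\to\chi_{[0,\rho]}$, we get
$$(D+M)'=\frac2{\rho^n}\int_{\p B_\rho(X_0)}|y|^a|\p_\rho G|^2-\frac{2s}\rho D.$$
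Together with \eqref{outer} this gives the identity in \eqref{Wprime}. The inequality is Cauchy--Schwarz.

If $W(\rho_0)<0$, then on $(0,\rho_0]$ we have $D-sH\le W\le W(\rho_0)$. Thus $H>0$, and $\rho H'\le2W(\rho_0)$ forces $H\to\infty$. Moreover $\mathcal N=s+W/H$ and
$$\Big(\frac WH\Big)'\ge\frac2{\rho H^2}(D-sH)(D-sH-W)=\frac{2M(sH-D)}{\rho H^2}\ge0.\qedhere$$
\end{proof}

\begin{lem}\label{compact}
Let $G_k$ be local minimizers in $B_1$, bounded in $L^2(B_1)$, whose weights converge. Then a subsequence converges strongly in $H^1_{\rm loc}(B_1)$ to a vector $G$ which is a local minimizer, for the limit weights, in every smaller ball.
\end{lem}

\begin{proof}
By the Caccioppoli inequality we may assume that $G_k\to G$ weakly in $H^1_{\rm loc}$, strongly in $L^2_{\rm loc}$ and a.e. on $\B_1$. We may also assume that the measures $|y|^a|\nabla G_k|^2dX$ converge weakly. Then $G$ is admissible.

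Let $\tilde G$ be admissible and equal to $G$ outside a smaller ball. Given $\eta>0$, choose an annulus $A=B_{\rho+\delta}\setminus B_\rho$ outside that ball on which $G$ and all $G_k$, for large $k$, have Dirichlet energy at most $\eta$, with $\delta\le\eta$. Take cutoff functions $\zeta_1,\zeta_2$ with disjoint supports, with $\zeta_1=1$ in $B_\rho$ and $\zeta_2=1$ outside $B_{\rho+\delta}$. Define componentwise
$$F_k=\min(\tilde G,G_k)+\zeta_1(\tilde G-G_k)^++\zeta_2(G_k-\tilde G)^+.$$
At each point either $F_k\le\tilde G$ or $F_k\le G_k$, so $F_k$ is admissible. It equals $\tilde G$ in $B_\rho$ and $G_k$ outside $B_{\rho+\delta}$. Its energy in $A$ is at most $C\eta+C\delta^{-2}\|G_k-G\|_{L^2(A)}^2$. Therefore
$$\limsup_k\J(G_k,B_\rho)\le\J(\tilde G,B_\rho)+C\eta.$$
Both terms of $\J$ are lower semicontinuous. Hence $G$ is a minimizer, and the choice $\tilde G=G$ gives the strong convergence.
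\end{proof}

The next lemma is a Faber--Krahn inequality on the sphere. Such inequalities appear in \cite{TVZ,TTV}, and for $s=1/2$ one is used to classify blow-ups in \cite[Section 4]{DTo}. Since we need the equality case, we give a proof by polarization, following an idea of \cite{Br}. Set
$$\Q(\phi,\psi)=\int_{\p B_1}|y|^a\big(\nabla_S\phi\cdot\nabla_S\psi-s(n-s)\phi\psi\big).$$
Since $U$ is $s$-homogeneous, the formula for $L_aU$ gives
\begin{equation}\label{QU}
\Q(U,\psi)=-c\int_{\p B_1\cap P}|x_n|^{-s}\psi.
\end{equation}

\begin{lem}\label{FK}
Let $\phi\in H^1(\p B_1)$ be nonnegative and nonzero. Suppose that its trace vanishes on at least half of the equator $\p\B_1$. Then $\Q(\phi,\phi)\ge0$, with equality only if $\phi$ is a multiple of some $U^\nu$.
\end{lem}

\begin{proof}
By compactness of the trace, the Rayleigh quotient has a minimizer in this class. Let $\phi$ be any minimizer. It solves the eigenvalue equation in $\{y\ne0\}$.

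For a unit $\nu\in\R^n$, let $\phi_\nu$ be the reflection of $\phi$ across $\{x\cdot\nu=0\}$. The function equal to $\max(\phi,\phi_\nu)$ on $\{x\cdot\nu>0\}$ and to $\min(\phi,\phi_\nu)$ elsewhere is again a minimizer. So $|\phi-\phi_\nu|$ solves the eigenvalue equation in $\{x\cdot\nu>0,\ y>0\}$. By the strong maximum principle, $\phi-\phi_\nu$ does not change sign there.

Write $\int_{\p B_1}x\phi=c\nu_0$ with $c\ge0$ and $|\nu_0|=1$. Then
$$\int_{\p B_1\cap\{x\cdot\nu>0\}}(x\cdot\nu)(\phi-\phi_\nu)=c\,\nu_0\cdot\nu,$$
so $\phi\ge\phi_\nu$ on $\{x\cdot\nu>0\}$ whenever $\nu\cdot\nu_0\ge0$. Thus on each parallel $\phi$ is a nondecreasing function of $x\cdot\nu_0$. The same holds for its trace, which must then vanish on $\{x\cdot\nu_0<0\}$.

Hence $\phi$ is a first eigenfunction among functions whose trace vanishes on $\{x\cdot\nu_0<0\}$. By \eqref{QU}, $U^{\nu_0}$ is an eigenfunction of the same problem, with eigenvalue $s(n-s)$, and it is positive for $y\neq0$. So $\phi$ is a multiple of $U^{\nu_0}$.
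\end{proof}

We call \emph{two-plane profile} a vector whose only nonzero components are $A_iU^\nu$ and $A_jU^{-\nu}$.

\begin{prop}\label{homog}
Let $G$ be a global minimizer, homogeneous of degree $\kappa\in[0,s]$.
\begin{enumerate}
\item[(a)] If $g_i\not\equiv0$ vanishes on at least half of the equator, then $\kappa=s$ and $g_i=A_iU^\nu$. If two components are nonzero, then $G$ is a two-plane profile.
\item[(b)] If $g_i=A_iU^\nu$ with $A_i>0$, then $A_i\ge\lambda_i$, with equality if the other components vanish. For a two-plane profile, $A_i^2-\lambda_i^2=A_j^2-\lambda_j^2$.
\item[(c)] If all the weights vanish, then $G$ is constant or a two-plane profile with $A_i=A_j$.
\end{enumerate}
\end{prop}

\begin{proof}
By \eqref{outer}, the Rayleigh quotient on $\p B_1$ of a nonzero component is $\kappa(\kappa+n-2s)\le s(n-s)$. So the first claim in (a) follows from Lemma \ref{FK}. It shows that every nonzero component is positive on at least half of the equator, and the second claim follows.

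For (b), take $\nu=e_n$ and deform $g_i$ by $X\mapsto X+t\zeta(X)e_n$, where $\zeta$ is a test function. The derivative at $t=0$ of the Dirichlet energy is
$$A_i^2\int T\cdot\nabla\zeta,\qquad T=|y|^a\big(|\nabla U|^2e_n-2U_n\nabla U\big).$$
The field $T$ is divergence free off $P$, and it has no flux through $P\setminus L$. A computation gives $2U_n\p_rU-|\nabla U|^2\cos\theta=|\nabla U|^2$. Integrating by parts outside $\{r<\delta\}$ and letting $\delta\to0$, we find $\int T\cdot\nabla\zeta=c_s\int_L\zeta$. Including the measure term, the derivative of $\J$ is
$$c_s(A_i^2-\lambda_i^2)\int_L\zeta.$$
The deformation is admissible if $t\zeta\ge0$. It is admissible with either sign if the other components vanish, or if we deform all components together. This proves (b).

In (c), if only one component is nonzero, it is $a$-harmonic and nonnegative in $\R^{n+1}$, hence constant. Otherwise we apply (a) and (b).
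\end{proof}

\section{Local behavior of minimizers}\label{s3}

\subsection{Continuity}\label{s31}
At this stage a H\"older estimate with a non-optimal exponent is enough.

\begin{prop}\label{cont}
Let $G$ be a local minimizer in $B_1$, and let $K=\|G\|_{L^2(B_1)}+\max\lambda_i$. Then $G$ is continuous in $B_1$ and $\|G\|_{C^{0,s/2}(B_{1/2})}\le C(n,s,N)K$. Each $g_i$ is $a$-harmonic in $B_1\setminus\{y=0,\ g_i=0\}$. If $X_0\in\B_1$ and $G(X_0)=0$, then $W\ge0$ at $X_0$ for all radii.
\end{prop}

\begin{proof}
Let $Z$ be the set of points of $\B_1$ at which $W\ge0$ for all radii. It is relatively closed.

\smallskip
{\it Step 1 - Points outside $Z$.} Let $X_0\in\B_1\setminus Z$ and $\kappa=\mathcal N(0^+)\in[0,s)$. By Proposition \ref{weiss}, as $\rho\to0$ we have $H\to\infty$, $D/H\to\kappa$ and $\rho H'/H\to2(\kappa-s)$. By Lemma \ref{compact}, a sequence of the functions $G_{X_0,\rho}/\sqrt{H(\rho)}$ converges to a global minimizer with zero weights. For this limit, $H=\rho^{2(\kappa-s)}$ and $D=\kappa H$. Equality then holds in \eqref{Wprime}, so the limit is $\kappa$-homogeneous. Proposition \ref{homog}(c) gives $\kappa=0$.

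Fix a small $\delta>0$, and choose $\rho_0$ with $\mathcal N(\rho_0)<\delta$. This inequality persists for centers $X$ in a small thin ball around $X_0$, and by monotonicity for all radii $\rho\le\rho_0$. The Poincar\'e and trace inequalities give a constant vector $\bar G$ with
$$\int_{\B_1}|G_{X,\rho}-\bar G|^2+\int_{\p B_1}|y|^a|G_{X,\rho}-\bar G|^2\le C\delta H.$$
For small $\delta$ it follows that $|\bar G|^2\ge cH$. So there is an index $i$, necessarily unique, such that $g_i>0$ on more than $3/4$ of $\B_\rho(X)$. This index is locally constant in $(X,\rho)$, hence constant.

By the Lebesgue density theorem, $g_i>0$ a.e. in a thin neighborhood of $X_0$. Therefore the other components vanish there, and $g_i$ is $a$-harmonic and positive near $X_0$.

\smallskip
{\it Step 2 - Points of $Z$.} Let $X_0\in Z\cap\B_{3/4}$ and $\rho\le1/8$. Then $\rho H'\ge-2M\ge-CK^2$, so $H(\rho)\le CK^2|\log\rho|$. Since $L_ag_i\ge0$, we get $|G|\le CK\rho^{s/2}$ in $B_\rho(X_0)$.

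Now let $X\in B_{1/2}$ and $d=\min(\operatorname{dist}(X,Z),1/16)$. By Step 1, each $g_i$ is either $a$-harmonic in $B_d(X)$ or zero on its thin part. Also $|G|\le CKd^{s/2}$ in $B_d(X)$. The H\"older bound follows from (R). By scaling, $G$ is continuous in $B_1$, and $Z$ is the zero set of $G$ in $\B_1$.
\end{proof}

\subsection{Non-degeneracy}
From now on the weights of $G$ are positive.

\begin{prop}\label{nondeg}
If $X_0\in F(g_i)$ and $B_{2\rho}(X_0)\subset B_1$, then $\sup_{B_\rho(X_0)}g_i\ge c\lambda_i\rho^s$, with $c=c(n,s)>0$.
\end{prop}

\begin{proof}
After scaling, $X_0=0$, $\rho=\lambda_i=1$ and $g=g_i\le\eta$ in $\ov B_1$. We show that $g=0$ on $\B_{1/2}$ if $\eta$ is small.

Let $\rho_k=\frac12+2^{-k-2}$ and $\sigma_k=\mathcal L_n(\B_{\rho_k}\cap\{g>0\})$. Take $0\le\phi_k\le1$ on $\R^n$, equal to $0$ in $\B_{\rho_{k+1}}$ and to $1$ outside $\B_{\rho_k}$, with $\|\phi_k\|_{C^2}\le C4^k$. Let $\psi_k$ be the $a$-harmonic Poisson extension of $C_0\eta\phi_k$, where $C_0$ is so large that $\psi_k\ge2\eta$ on $\p B_1$ for all $k$. Then $L_a\psi_k$ is a measure on the thin space with density bounded by $C4^k\eta$.

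The function $z=(g-\psi_k)^+$ has compact support in $B_1$, and its trace vanishes outside $\B_{\rho_k}\cap\{g>0\}$. Comparing $g$ with $g-z$ gives
\begin{align*}
\int|y|^a|\nabla z|^2+c_s\sigma_{k+1}&\le-2\int|y|^a\nabla\psi_k\cdot\nabla z\\
&\le C4^k\eta\,\|z\|_{L^{\frac{2n}{n-2s}}(\B_1)}\,\sigma_k^{\frac12+\frac sn}.
\end{align*}
By the Sobolev trace inequality, $\sigma_{k+1}\le C16^k\eta^2\sigma_k^{1+2s/n}$. Hence $\sigma_k\to0$ if $\eta$ is small.
\end{proof}

\section{Blow-up limits and absence of triple points}\label{s4}

We do not yet know that $G$ grows at most like $\rho^s$ from its zeros. For this reason we normalize the rescalings by $\mu(\rho)=\sqrt{1+H(\rho)}$.

\begin{prop}\label{blow}
Let $X_0\in\B_1$, $G(X_0)=0$ and $\rho_k\to0$. Along a subsequence, $\mu(\rho_k)\to\mu\in[1,\infty]$, and $G_{X_0,\rho_k}/\mu(\rho_k)$ converges locally uniformly to an $s$-homogeneous global minimizer $G_0$ with weights $\lambda_i/\mu$. The $i$-th component of $G_0$ vanishes if $X_0\notin F(g_i)$. Moreover:
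\begin{enumerate}
\item[(a)] if $\mu=\infty$, then $G_0$ is a two-plane profile with $A_i=A_j$;
\item[(b)] if $\mu<\infty$, then $G_{X_0,\rho_k}\to\mu G_0$. This limit is a minimizer for the original weights, and its $i$-th component is nonzero whenever $X_0\in F(g_i)$.
\end{enumerate}
\end{prop}

\begin{proof}
For small $\rho$, $W$ is nonnegative and bounded, so $|\rho H'|\le C$. Hence the normalized rescalings are bounded in $L^2(B_R)$ for every $R$. By Lemma \ref{compact} and Proposition \ref{cont}, a subsequence converges in $H^1_{\rm loc}$ and locally uniformly. Since $W(R\rho_k)-W(0^+)\to0$, the limit is $s$-homogeneous by \eqref{Wprime}.

If $X_0\notin F(g_i)$, then $g_i$ vanishes on a thin neighborhood of $X_0$. By (R), $g_i=O(|y|^{2s})$, and this component disappears in the limit. If $\mu=\infty$, then $G_0$ has $H(1)=1$, and (a) follows from Proposition \ref{homog}(c). Part (b) follows from Proposition \ref{nondeg}.
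\end{proof}

\begin{cor}\label{triple}
No point belongs to three different free boundaries.
\end{cor}

\begin{proof}
Suppose that $X_0$ is such a point. By Proposition \ref{homog}(a), case (b) above never occurs. Let $\vartheta_i(\rho)$ be the proportion of $\B_\rho(X_0)$ occupied by $\{g_i>0\}$. By case (a) and uniform convergence, as $\rho\to0$ two of these numbers are $\frac12+o(1)$ and the others are $o(1)$. By continuity in $\rho$, the two indices do not depend on $\rho$. Thus there is $l$ with $X_0\in F(g_l)$ and $\vartheta_l(\rho)\to0$.

Normalize the rescalings of $g_l$ to have supremum $1$ in $B_1$. They are subsolutions, so they are precompact in $L^2_{\rm loc}(B_1)$. Every limit is $a$-harmonic off $\B_1$ and vanishes on it, hence it is at most $C|y|^{2s}$ in $B_{1/2}$. By the local maximum principle, for a small fixed $\eta$ and all small $\rho$,
$$\sup_{B_{\eta\rho}(X_0)}g_l\le\big(C\eta^{2s}+o(1)\big)\sup_{B_\rho(X_0)}g_l\le\eta^{3s/2}\sup_{B_\rho(X_0)}g_l.$$
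Iterating this inequality contradicts Proposition \ref{nondeg}.
\end{proof}

Near a two-phase point the remaining components therefore vanish on the thin space. From now on we take $N=2$. Every blow-up limit at a two-phase point is then a two-plane profile.

\section{Viscosity formulation around two-phase points}\label{s5}

In the next definition the functions $U^{\pm\nu}$ are centered at $X_0$, and $o$ stands for $o(|X-X_0|^s)$.

\begin{defn}\label{visc}
Let $g_1,g_2\ge0$ be continuous in $B_1$, with $g_1g_2=0$ on $\B_1$, and let each $g_i$ be $a$-harmonic in $B_1\setminus\{y=0,\ g_i=0\}$. The pair is a \emph{viscosity solution} to \eqref{EL} if the following hold for $\{i,j\}=\{1,2\}$, $X_0\in F(g_i)$, $|\nu|=1$ and $A_i,A_j>0$.
\begin{enumerate}
\item[(i)] If $g_i\le A_iU^\nu+o$, then $A_i\ge\lambda_i$.
\item[(ii)] If $g_i\ge A_iU^\nu+o$ with $A_i>\lambda_i$, then $X_0\in F(g_j)$. If in addition $g_j\le A_jU^{-\nu}+o$, then $A_i^2-\lambda_i^2\le A_j^2-\lambda_j^2$.
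\end{enumerate}
\end{defn}

As in \cite[Section 5]{DTo}, we read these conditions off the blow-up limits.

\begin{prop}\label{minvisc}
Local minimizers are viscosity solutions.
\end{prop}

\begin{proof}
We have $G(X_0)=0$, so we may blow up at $X_0$. In each case below one of the two components is $O(|X-X_0|^s)$, which excludes $\mu=\infty$. Let $(u_1,u_2)$ be a limit of $G_{X_0,\rho_k}$.

In (i) we have $0\not\equiv u_i\le A_iU^\nu$. By Proposition \ref{homog}, $u_i=AU^\nu$ with $\lambda_i\le A\le A_i$.

In (ii), suppose first that $X_0\notin F(g_j)$. Then $u_j=0$ and $u_i\ge A_iU^\nu$. For a radial test function $\varphi$ and small $|t|$, the function $u_i+t\varphi U^\nu$ has the same positivity set as $u_i$. Minimality and homogeneity give $\Q(u_i,U^\nu)=0$. By \eqref{QU}, $u_i$ vanishes on $\{y=0,\ x\cdot\nu<0\}$. Proposition \ref{homog} then yields $u_i=\lambda_iU^\nu$, against $A_i>\lambda_i$.

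So $X_0\in F(g_j)$. If also $g_j\le A_jU^{-\nu}+o$, the limit is a two-plane profile with $u_i=A_i'U^\nu$ and $u_j=A_j'U^{-\nu}$, where $A_i'\ge A_i$ and $A_j'\le A_j$. We conclude by Proposition \ref{homog}(b).
\end{proof}

\begin{defn}
A function $g$ is \emph{$\eps$-flat} in $B_\rho(X_0)$, with direction $\nu$ and amplitude $\alpha$, if in that ball
$$\alpha U((x-x_0)\cdot\nu-\eps\rho,y)\le g\le\alpha U((x-x_0)\cdot\nu+\eps\rho,y).$$
A pair $(g_1,g_2)$ is $\eps$-flat with parameters $(\nu,\tau)$, where $\tau\ge0$, if $g_1$ and $g_2$ are $\eps$-flat with directions $\nu$ and $-\nu$ and amplitudes $\alpha_i=(\lambda_i^2+\tau)^{1/2}$.
\end{defn}

\begin{rem}\label{param}
By \eqref{boost}, changing $\nu$ and $\log\alpha$ by $O(\eps)$ changes the flatness by $O(\eps)$. Conversely, if $g$ is $\eps$-flat in a ball for two choices of $(\nu,\log\alpha)$, with $\eps$ small, then these differ by $O(\eps)$. If $g$ is $\eps$-flat in $B_\rho(X_0)$, $X_1\in F(g)$ and $B_{\rho'}(X_1)\subset B_\rho(X_0)$, then $g$ is $2\eps\rho/\rho'$-flat in $B_{\rho'}(X_1)$.
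\end{rem}

\begin{lem}\label{start}
Let $X_0$ be a two-phase point of a local minimizer, and let $\eps>0$. Then $(g_1,g_2)$ is $\eps$-flat in $B_\rho(X_0)$ for some arbitrarily small $\rho$.
\end{lem}

\begin{proof}
By Propositions \ref{blow} and \ref{homog}, after a rotation there are $\rho_k\to0$ and $\tau_k\ge0$ such that
$$u_k=(\lambda_1^2+\tau_k)^{-1/2}(g_1)_{X_0,\rho_k}\to U,\qquad v_k=(\lambda_2^2+\tau_k)^{-1/2}(g_2)_{X_0,\rho_k}\to U^{-e_n}$$
locally uniformly. When $\mu=\infty$, we take $\tau_k=A_1^2\mu(\rho_k)^2$. For large $k$ we have $v_k>0$, and so $u_k=0$, on $\B_2\cap\{x_n\le-\eps/2\}$.

Let $z_k$ be either $U(x_n+\eps,y)-u_k$ or $u_k-U(x_n-\eps,y)$. By the above and uniform convergence, $z_k\ge0$ on $\B_2$ for large $k$. Moreover $z_k$ is $a$-harmonic for $y>0$, and it converges uniformly to a function which is positive for $y>0$. Hence $z_k\ge ch_1-o(1)h_2$ in $B_2\cap\{y>0\}$, where $h_1$ and $h_2$ are the $a$-harmonic measures of $\p B_2\cap\{y>1\}$ and $\p B_2\cap\{y>0\}$. These are comparable in $B_1$ by the boundary Harnack principle, so $z_k\ge0$ in $B_1$. The argument for $v_k$ is the same.
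\end{proof}

\begin{rem}\label{contact}
Two-phase points do occur. Let $G^K$ minimize $\J(\cdot,B_1)$ with boundary values $K(U,U^{-e_n})$, and let $G^\infty$ be a limit of $G^K/K$ as $K\to\infty$. With $I=\int_{\p B_1}|y|^aU^2$, the Dirichlet energy of $G^\infty$ is at most $2sI$. A component vanishing on $\B_1$ would by itself have energy at least $2sI$, and the other component is not constant. So neither component of $G^\infty$ vanishes identically on $\B_1$.

Choose $X_1\in\B_1$ with $g_1^\infty(X_1)>0$, close to a zero of $g_1^\infty$ in $\B_1$. By the Harnack inequality, $g_1^K$ has a zero nearby for large $K$. At the zero closest to $X_1$, the Hopf lemma gives $g_1^K\ge cKU^\nu+o$. By Definition \ref{visc}(ii), this is a two-phase point.
\end{rem}

\section{Flat free boundaries: the linearized problem}\label{s6}

\subsection{The first angular mode}
The equation $L_a(U_nq)=0$ is the linearization found in \cite{DR,DSS}. We reduce it to the Laplace equation in the variables $(x',r)\in\R^n$. Let $\omega(\theta)=c\sin^a\theta\cos^{4s}(\theta/2)$, normalized to have integral $1$ on $(0,\pi)$, and set
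$$[q](x',r)=\int_0^\pi q(x',r\cos\theta,r\sin\theta)\,\omega(\theta)\,d\theta.$$

\begin{lem}\label{mode}
Let $\mathcal O$ be open, disjoint from $L$ and invariant under rotations about $L$. Suppose that $U_nq$ is $a$-harmonic in $\mathcal O\setminus P$ and vanishes on $\mathcal O\cap P$. Then $q$ is smooth in $\mathcal O$, and $[q]$ is harmonic in $(x',r)$. If $\mathcal O=B_1\setminus L$ and $|q|\le1$, then $|q-[q]|\le Cr^2$ in $B_{1/2}$.
\end{lem}

\begin{proof}
Smoothness follows from (R). Since $|y|^aU_n^2=c\,\omega(\theta)/r$, the equation $\operatorname{div}(|y|^aU_n^2\nabla q)=0$ reads
\begin{equation}\label{polar}
\Delta_{x'}q+q_{rr}+r^{-2}\omega^{-1}(\omega q_\theta)_\theta=0,
\end{equation}
and $\omega q_\theta=0$ at $\theta=0,\pi$. Integration in $\theta$ shows that $[q]$ is harmonic.

In the variable $z=\cos\theta$, the angular operator is the Jacobi operator $(1-z^2)\p_z^2+2(s-z)\p_z$. Its eigenvalues are $-j(j+1)$, $j\ge0$. Hence $S(x',r)=\|q-[q]\|_{L^2(\omega d\theta)}$ satisfies $\Delta S\ge2S/r^2$ where $S>0$.

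Let $|x_0'|\le3/4$. The functions $1/r$ and
$$\Psi=|x'-x_0'|^4+(n+1)^2(r^2-r^4)$$
are supersolutions of $\Delta-2/r^2$. Since $S\le1$, the maximum principle in $\{|x'-x_0'|<1/8,\ 0<r<1/8\}$ gives $S\le C\Psi+\delta/r$ for every $\delta>0$. Thus $S(x_0',r)\le Cr^2$. The function $q-[q]$ also solves \eqref{polar}. We obtain the pointwise bound by applying (R) and interior estimates to $U_n(q-[q])$ in balls of radius comparable to $r$.
\end{proof}

\subsection{Relaxed limits}\label{s62}
Let $g_k\ge0$ be continuous and $a$-harmonic away from their zero sets. Suppose that they are $\eps_k$-flat in $B_1$ with direction $e_n$ and amplitude $1$, where $\eps_k\to0$. On $\{g_k>0\}$ define $w_k\in[-1,1]$ by
$$g_k(X)=U(x_n+\eps_kw_k(X),y).$$
This is a variant of the domain variation of \cite{DR}. By \eqref{taylor},
$$q_k:=\frac{g_k-U}{\eps_kU_n}=w_k+O(\eps_k/r)\qquad\text{for }r>2\eps_k.$$
By (R), along a subsequence $q_k$ and $w_k$ converge locally uniformly in $B_1\setminus L$ to a function $w$. Lemma \ref{mode} applies to $w$.

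Let $\ov w(X_0)$ and $\un w(X_0)$ be the upper and lower limits of $w_k(X)$ as $k\to\infty$ and $X\to X_0$. These functions are respectively upper and lower semicontinuous, and they equal $w$ off $L$. Let $\varphi_k\to\varphi$ uniformly, with $\varphi$ continuous. A covering argument shows that on a compact set
\begin{equation}\label{order}
\begin{aligned}
\varphi<\un w&\quad\Longrightarrow\quad U(x_n+\eps_k\varphi_k,y)\le g_k\ \text{ for large }k,\\
\varphi>\ov w&\quad\Longrightarrow\quad U(x_n+\eps_k\varphi_k,y)\ge g_k\ \text{ for large }k.
\end{aligned}
\end{equation}
In the first line, the inequality extends from $\{y\ne0\}$ to the thin space by continuity. Conversely, if one of the inequalities on the right holds in an open set for all large $k$, then $\varphi\le\un w$, respectively $\varphi\ge\ov w$, in that set.

Set $p=[w]$. Extend $p$ to $\{r=0\}$ in two ways, by $\ov p(x',0)=\ov w(x',0,0)$ and by $\un p(x',0)=\un w(x',0,0)$. By Lemma \ref{mode},
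\begin{equation}\label{wp}
|\ov w-\ov p|+|\un w-\un p|\le Cr^2\quad\text{in }B_{1/2}.
\end{equation}
In particular $\ov p$ is upper semicontinuous and $\un p$ is lower semicontinuous. We say that $\un p$ is \emph{touched from below} at $x_0'$ if there is a quadratic polynomial $\pi(x')$ with $\pi\le\un p(\cdot,0)$ near $x_0'$ and equality at $x_0'$. Touching $\ov p$ from above is defined symmetrically.

\begin{lem}\label{normal}
If $\pi$ touches $\un p$ from below at $x_0'$, then the limit
$$\p_r\un p(x_0')=\lim_{r\to0^+}\frac{p(x_0',r)-\un p(x_0',0)}r\in(-\infty,+\infty]$$
exists. For every $b<\p_r\un p(x_0')$ we have $\un p\ge\pi+br$ near $(x_0',0)$. The symmetric statement holds for $\ov p$, with $\p_r\ov p(x_0')\in[-\infty,+\infty)$.
\end{lem}

\begin{proof}
The function $p-\pi+\frac12(\Delta\pi)r^2$ is bounded and harmonic, and its boundary values near $x_0'$ are nonnegative. So near $(x_0',0)$ it is the sum of two terms. One is smooth and vanishes on $\{r=0\}$. The other is the Poisson integral of a bounded function $h\ge0$ with compact support. The Poisson integral divided by $r$ equals
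$$c\int h(z)\,\big(|x'-z|^2+r^2\big)^{-n/2}dz.$$
For $x'=x_0'$ this has a limit as $r\to0$, by monotone convergence. By Fatou's lemma, its lower limit as $(x',r)\to(x_0',0)$ is no smaller.
\end{proof}

\subsection{The limiting boundary conditions}\label{s63}
We use exact solutions as barriers. Given $c,\gamma,b\in\R$ and $\xi\in\R^{n-1}$, put
$$Y=(x'-\xi,\ x_n+\eps c,\ y),\qquad\psi_c=Y_n+\eps\gamma|Y|^2,\qquad\sigma=1+2\eps\gamma Y_n+\eps^2\gamma^2|Y|^2,$$
and define
$$V_c^\pm=(1+s\eps b)\,\sigma^{-n/2}\,U(\pm\psi_c,y).$$
For small $\eps$ these functions have the following properties in $B_1$, uniformly for bounded $c$.
\begin{itemize}
\item[(B1)] $V_c^\pm$ is $a$-harmonic away from its zero set. Indeed, $L_a$-harmonicity is preserved by the Kelvin transform $f\mapsto|Y|^{2s-n}f(Y/|Y|^2)$. Up to the factor $1+s\eps b$, $V_c^\pm$ is obtained from $U^{\pm e_n}$ by a Kelvin transform, a translation by $\eps\gamma e_n$, and a second Kelvin transform.
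\item[(B2)] On $\{y=0,\ \psi_c=0\}$ we have $|\nabla\psi_c|=1$ and $\sigma=1+O(\eps^2)$. So at each point of this set, $V_c^\pm=(1+s\eps b+O(\eps^2))U^{\pm\nu}+o$ with $\nu=\nabla\psi_c$. Also, $\psi_c$ is strictly increasing in $c$.
\item[(B3)] By \eqref{boost}, $V_c^\pm=U(\pm x_n+\eps\varphi^\pm_{c,\eps},y)$. As $\eps\to0$, $\varphi^\pm_{c,\eps}$ converges uniformly to a continuous function
$$\varphi_c^\pm=\pm\big(c+\gamma|x'-\xi|^2\big)+br+O(|\gamma|r^2),$$
whose last term does not depend on $c$ or $b$.
\end{itemize}
We will also use the maximum principle in the following form.
\begin{itemize}
\item[(C)] Let $u,v\ge0$ be continuous in $\ov B$, where $B$ is centered on the thin space, and $a$-harmonic away from their thin zero sets. If $u\le v$ on $\p B$ and $\B\cap\{u>0\}\subset\{v>0\}$, then $u\le v$ in $B$.
\end{itemize}

Now let $(g_{1,k},g_{2,k})$ be viscosity solutions which are $\eps_k$-flat in $B_1$ with parameters $(e_n,\tau_k)$ and amplitudes $\alpha_{i,k}$, where $\eps_k\to0$. Write
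$$g_{1,k}=\alpha_{1,k}U(x_n+\eps_kw_{1,k},y),\qquad g_{2,k}=\alpha_{2,k}U(-x_n+\eps_kw_{2,k},y).$$
Subsection \ref{s62}, applied after a reflection in $x_n$ when $i=2$, defines $\ov w_i,\un w_i,\ov p_i,\un p_i$. Set $\Lambda_k=\alpha_{1,k}^2+\alpha_{2,k}^2$. Along a subsequence,
$$\frac{\alpha_{i,k}^2}{\Lambda_k}\to m_i,\qquad\frac{\tau_k}{2s\eps_k\Lambda_k}\to\ell\in[0,\infty].$$
Here $m_1+m_2=1$, and $m_i\ge c>0$ because $\alpha_{1,k}/\alpha_{2,k}$ lies between $1$ and $\lambda_1/\lambda_2$. For fixed $b$,
\begin{equation}\label{slope}
\alpha_{i,k}^2\big(1+s\eps_kb+O(\eps_k^2)\big)^2-\lambda_i^2=\tau_k+2s\eps_k\Lambda_k\big(m_ib+o(1)\big).
\end{equation}

We also consider the \emph{one-phase case}. In it, there are no two-phase points in $B_1$, and only $g_{1,k}$ is assumed to be flat, with amplitude $(\lambda_1^2+\tau_k)^{1/2}$ and $\tau_k\ge0$. We then take $\Lambda_k=\alpha_{1,k}^2$ and $m_1=1$.

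\begin{prop}\label{limit}
For $\{i,j\}=\{1,2\}$, the following hold at points $x_0'$ with $|x_0'|<1/2$.
\begin{enumerate}
\item[(L0)] $\un p_i+\ov p_j\le0$ at $(x_0',0)$.
\item[(L1)] If $\ov p_i$ is touched from above, then $m_i\p_r\ov p_i\ge-\ell$.
\item[(L2)] If $\un p_i$ is touched from below and $m_i\p_r\un p_i>-\ell$, then $\un p_i+\ov p_j=0$ at $(x_0',0)$. Thus $\ov p_j$ is touched from above, and moreover $m_i\p_r\un p_i\le m_j\p_r\ov p_j$.
\end{enumerate}
In the one-phase case, {\rm(L1)} holds for $i=1$, and $\p_r\un p_1\le-\ell$ wherever $\un p_1$ is touched from below.
\end{prop}

\begin{proof}
We take $i=1$, $X_0=(x_0',0,0)$ and $B=B_\delta(X_0)$ with $\delta$ small. All barriers are built with $\eps=\eps_k$.

\smallskip
{\it Step 1 - Proof of {\rm(L0)}.} Let $c<\un w_1(X_0)$. For small $\delta$ and large $k$ we have $g_{1,k}>0$ on $\B\cap\{x_n>-\eps_kc\}$. Hence $\B\cap\{g_{2,k}>0\}\subset\{x_n<-\eps_kc\}$.

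Take $\xi=x_0'$. Choose $-\gamma$ large, and then $b$ large, so that $\varphi_c^->1$ on $\p B$. Since $\gamma<0$, $V_c^-$ is positive on $\{x_n<-\eps_kc\}$. By \eqref{order} and (C), $g_{2,k}\le\alpha_{2,k}V_c^-$ in $B$. Therefore $\ov w_2(X_0)\le-c$.

\smallskip
{\it Step 2 - Proof of {\rm(L2)}.} Let $\pi_0$ touch $\un p_1$ from below at $x_0'$, and fix $b_1<\p_r\un p_1(x_0')$ with $m_1b_1>-\ell$. Choose $\pi=c_0+\gamma|x'-\xi|^2$ with $\pi\le\pi_0-|x'-x_0'|^2$ and equality at $x_0'$. Consider the barriers $V_c^+$ with these $\gamma,\xi$ and with $b=b_1$. By Lemma \ref{normal} and \eqref{wp}, for small $\delta$ we have $\varphi_{c_0}^+<\un w_1$ in $\ov B\setminus\{X_0\}$, with equality at $X_0$.

Take $\eta>0$ so small that $\varphi_{c_0}^++\eta<\un w_1$ on $\p B$. By \eqref{order}, for large $k$ the inequality
\begin{equation}\label{slide}
\alpha_{1,k}V_c^+\le g_{1,k}
\end{equation}
holds on $\p B$ for all $|c-c_0|\le\eta$, and in $\ov B$ for $c=c_0-\eta$. Along a subsequence it fails in $B$ for $c=c_0+\eta$.

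Let $c_k$ be the largest $c\le c_0+\eta$ such that $\ov\B\cap\{\psi_c>0\}\subset\{g_{1,k}>0\}$. By (C), $c_0-\eta\le c_k<c_0+\eta$, and \eqref{slide} holds in $B$ for $c=c_k$. By maximality, there is $X_k\in\ov\B$ with $\psi_{c_k}(X_k)=0$ and $g_{1,k}(X_k)=0$. This point is not on $\p B$, by \eqref{slide} with $c=c_0+\eta$. So $X_k\in F(g_{1,k})$.

By (B2), \eqref{slope} and Definition \ref{visc}(ii), $X_k\in F(g_{2,k})$ for large $k$. In the one-phase case this is a contradiction, which proves the claim made for that case.

In the two-phase case, there are thin points arbitrarily close to $X_k$ where $g_{2,k}>0$. At such points $w_{2,k}>x_n/\eps_k$. Since $\psi_{c_k}(X_k)=0$, any limit $X_*\in L\cap\ov B$ of the $X_k$ satisfies $\ov w_2(X_*)\ge-\pi(x_*')-\eta$. Letting $\eta,\delta\to0$ and using upper semicontinuity, we get $\ov w_2(X_0)\ge-\un w_1(X_0)$. By (L0), equality holds and $-\pi_0$ touches $\ov p_2$ from above at $x_0'$.

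Now fix $b_2>\p_r\ov p_2(x_0')$, and consider $V_c^-$ with the same $\gamma,\xi$ and with $b=b_2$. Repeat the construction of $c_k$ and $X_k$, with $\delta$ and $\eta$ so small that also $\varphi_{c_0}^--\eta>\ov w_2$ on $\p B$. Since the phases are disjoint, the relatively open set $\B\cap\{g_{2,k}>0\}$ is contained in $\{\psi_{c_k}<0\}$. By \eqref{order} and (C), $g_{2,k}\le\alpha_{2,k}V_{c_k}^-$ in $B$. Definition \ref{visc}(ii) at $X_k$, together with (B2) and \eqref{slope}, gives $m_1b_1\le m_2b_2$. This proves (L2).

\smallskip
{\it Step 3 - Proof of {\rm(L1)}.} Fix $b_1>\p_r\ov p_1(x_0')$. As above, we find barriers with $\varphi_{c_0}^+>\ov w_1$ in $\ov B\setminus\{X_0\}$ and equality at $X_0$. Take $\eta$ with $\varphi_{c_0}^+-\eta>\ov w_1$ on $\ov B\setminus B_{\delta/2}(X_0)$.

Let $c_k$ be the smallest $c\ge c_0-\eta$ such that $\B\cap\{g_{1,k}>0\}\subset\{\psi_c>0\}$. Along a subsequence, $c_0-\eta<c_k\le c_0+\eta$, and $g_{1,k}\le\alpha_{1,k}V_{c_k}^+$ in $B$ by (C). For $c_0-\eta<c<c_k$ there are thin points where $g_{1,k}>0$ and $\psi_c\le0$. They lie in $B_{\delta/2}(X_0)$, by the choice of $\eta$. Letting $c\to c_k$, we obtain a point of $F(g_{1,k})\cap B$ where $\psi_{c_k}=0$. Definition \ref{visc}(i) and \eqref{slope} give $m_1b_1\ge-\ell$.
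\end{proof}

\subsection{Comparison and regularity}
Let $\mathcal C=\{|x'-x_0'|\le\rho,\ 0\le r\le\rho'\}$, and let $\p'\mathcal C$ be the union of its top and its side. A \emph{relaxed solution} in $\mathcal C$ is a pair of bounded functions $p_1,p_2$, harmonic in the interior, together with lower and upper semicontinuous extensions $\un p_i\le\ov p_i$ to $\mathcal C$ that satisfy (L0)--(L2) on the open bottom.

\begin{lem}\label{comp}
Let $p$ and $q$ be relaxed solutions in $\mathcal C$, with the same $m_i$ and $\ell$. Let $\Psi$ be a harmonic quadratic polynomial, even in $r$. Then $\max\{\ov p_1-\un q_1,\ \ov q_2-\un p_2\}-\Psi$ attains its maximum over $\mathcal C$ on $\p'\mathcal C$.
\end{lem}

\begin{proof}
Suppose not. Then the conclusion still fails after adding $\delta r$, for a small $\delta>0$. Set
$$\Phi_1=\ov p_1(x',r)-\un q_1(z',r),\qquad\Phi_2=\ov q_2(z',r)-\un p_2(x',r).$$
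We maximize $\Phi_i-\Psi(x',r)+\delta r-|x'-z'|^2/\eta$ over $i\in\{1,2\}$ and $(x',r),(z',r)\in\mathcal C$. For small $\eta$, at every maximum both points lie outside $\p'\mathcal C$. For fixed $x'-z'$ the function is harmonic in $(x',r)$, so $r=0$ at every maximum.

Suppose that the maximum is attained for $i=1$; the other case is symmetric. Then $\ov p_1$ is touched from above at $x'$, and $\un q_1$ is touched from below at $z'$. Because of the term $\delta r$, we have $\p_r\ov p_1(x')<\p_r\un q_1(z')$. By (L1), $m_1\p_r\un q_1(z')>-\ell$. So (L2) gives
$$\ov q_2(z',0)=-\un q_1(z',0),\qquad m_1\p_r\un q_1(z')\le m_2\p_r\ov q_2(z').$$
By (L0), $-\un p_2(x',0)\ge\ov p_1(x',0)$. Hence $\Phi_2\ge\Phi_1$ at our point, which is therefore a maximum for $i=2$ as well. Repeating the argument for $i=2$, we arrive at
$$m_1\p_r\ov p_1(x')<m_1\p_r\un q_1(z')\le m_2\p_r\ov q_2(z')<m_2\p_r\un p_2(x')\le m_1\p_r\ov p_1(x'),$$
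a contradiction.
\end{proof}

\begin{prop}\label{reg}
In the setting of Subsection \ref{s63}, $\un w_i=\ov w_i=:w_i$ in $B_{1/2}$. If $0\in F(g_{1,k})\cap F(g_{2,k})$ for all $k$, then there are $\xi\in\R^{n-1}$ and $b\ge-\ell$, with $|\xi|+|b|\le C$, such that
\begin{equation}\label{expand}
\Big|w_1-\xi\cdot x'-\frac b{m_1}r\Big|+\Big|w_2+\xi\cdot x'-\frac b{m_2}r\Big|\le C|X|^{3/2}\quad\text{in }B_{1/2}.
\end{equation}
If moreover $F(g_{1,k})=F(g_{2,k})$ for all $k$, the right side can be replaced by $C|X|^2$. In the one-phase case, if $0\in F(g_{1,k})$, then $\ell\le C$ and $|w_1-\xi\cdot x'+\ell r|\le C|X|^2$. The constant $C$ is universal, and in particular independent of $\ell$.
\end{prop}

\begin{proof}
{\it Step 1 - Continuity.} Apply Lemma \ref{comp} with $q=p$ and
$$\Psi=2\rho^{-2}\big(|x'-x_0'|^2-(n-1)r^2\big).$$
The differences $\ov p_i-\un p_i$ vanish on the top of $\mathcal C$ and are at most $2$ on its side. Hence $(\ov p_i-\un p_i)(x_0',0)\le2(n-1)(\rho'/\rho)^2$. We let $\rho'\to0$ and use \eqref{wp}.

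\smallskip
{\it Step 2 - Decoupling.} Let $\mathcal C=\{|x'|\le1/4,\ 0\le r\le1/4\}$ and $\ell'=\ell/(m_1m_2)$. Let $\Sigma$ and $\Gamma$ be continuous in $\mathcal C$ and harmonic inside, with
$$\Sigma=m_1p_1-m_2p_2,\qquad\Gamma=-(p_1+p_2)\qquad\text{on }\p'\mathcal C,$$
and, on the bottom,
$$\p_r\Sigma=0,\qquad\Gamma\ge0,\qquad\p_r\Gamma\le\ell',\qquad\Gamma\,(\p_r\Gamma-\ell')=0.$$
For $\ell<\infty$, $\Gamma-\ell'r$ is the solution of a Signorini problem, whose data are compatible by (L0). By the theorem of Athanasopoulos and Caffarelli \cite{AtC}, such a solution is $C^{1,1/2}$ up to the bottom in a smaller cylinder, with norm bounded by its supremum. For $\ell=\infty$ we require $\Gamma=0$ on the bottom. This is compatible with the data, because (L2) gives $p_1+p_2=0$ on the dense set of points where $p_1$ is touched from below.

The pair $q_1=\Sigma-m_2\Gamma$, $q_2=-\Sigma-m_1\Gamma$ satisfies $q_1+q_2=-\Gamma$. On the bottom, $m_i\p_rq_i=-m_1m_2\p_r\Gamma$. So $q$ is a relaxed solution, and $q=p$ on $\p'\mathcal C$. Lemma \ref{comp} with $\Psi=0$, used in both orders, gives $q=p$.

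\smallskip
{\it Step 3 - Estimates.} Since the origin lies on both free boundaries, $p_1(0)=p_2(0)=0$. By even reflection, $\Sigma=\xi\cdot x'+O(|X|^2)$.

For $|x_0'|\le1/8$, compare $\Gamma$ with
$$C_1\big(|x'-x_0'|^2-(n-1)r^2\big)+C_2r.$$
We choose universal constants $C_1,C_2$ so that this function is at least $2$, and so at least $\Gamma$, on $\p'\mathcal C$. If $\ell'>C_2$, the difference between $\Gamma$ and this function cannot have a positive maximum on the bottom, since there we would have $\Gamma>0$ and $\p_r\Gamma=\ell'$. Hence $\Gamma=0$ on the bottom for $|x'|\le1/8$, and by odd reflection $\Gamma=\p_r\Gamma(0)\,r+O(|X|^2)$.

If $\ell'\le C_2$, we use the $C^{1,1/2}$ estimate. Since $\Gamma\ge0$ on the bottom and $\Gamma(0)=0$, we get $\Gamma=\p_r\Gamma(0)\,r+O(|X|^{3/2})$. In both cases \eqref{expand} follows from \eqref{wp}, with $b=-m_1m_2\p_r\Gamma(0)\ge-\ell$.

If $F(g_{1,k})=F(g_{2,k})$, then each line parallel to $e_n$ in $\B_{1/2}$ that meets $L$ contains a common free boundary point, for large $k$. Thin points of the two phases near it show that $w_1+w_2\ge0$ on $L$. So $\Gamma=0$ on the bottom, and the error is quadratic.

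\smallskip
{\it Step 4 - The one-phase case.} Here $\ell<\infty$, because $\un p_1$ is touched from below at some point, where $-\infty<\p_r\un p_1\le-\ell$. The proof of Lemma \ref{comp} applies to $\Phi_1$ alone, the contradiction being $-\ell\le\p_r\ov p_1<\p_r\un q_1\le-\ell$. As in Steps 1 and 2, $p_1$ is continuous and solves the Neumann problem $\p_rp_1=-\ell$. Since $|p_1|\le1$, integration against a fixed test function gives $\ell\le C$. We conclude by reflecting $p_1+\ell r$ evenly.
\end{proof}

\section{Improvement of flatness}\label{s7}

\begin{lem}\label{IF}
Let $\beta\in(0,1/2]$. There are $\rho,\eps_0>0$, depending on $\beta$, and a universal $C$, such that the following hold for viscosity solutions in $B_1$ and $\eps\le\eps_0$.
\begin{enumerate}
\item[(a)] Let $0$ be a two-phase point, and let the pair be $\eps$-flat in $B_1$. If $\beta=1/2$, assume also that $F(g_1)=F(g_2)$. Then the pair is $\rho^\beta\eps$-flat in $B_\rho$.
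\item[(b)] Let $0\in F(g_i)$, and assume that there are no two-phase points in $B_1$. If $g_i$ is $\eps$-flat in $B_1$ with amplitude at least $\lambda_i$, then it is $\rho^\beta\eps$-flat in $B_\rho$ with amplitude $\lambda_i$.
\end{enumerate}
In both cases the direction and the logarithms of the amplitudes change by at most $C\eps$.
\end{lem}

\begin{proof}
Fix $\rho$ so small that, in $\ov B_\rho$, the relevant error term in Proposition \ref{reg} is less than $\rho^{1+\beta}$. Suppose that (a) fails along a sequence with $\eps_k\to0$ and direction $e_n$. With $\xi$ and $b$ as in \eqref{expand}, set
$$\nu_k=\frac{(\eps_k\xi,1)}{|(\eps_k\xi,1)|},\qquad\tau_k'=(\tau_k+2s\eps_k\Lambda_kb)^+.$$
Since $b\ge-\ell$, we have $\tau_k'=\tau_k+2s\eps_k\Lambda_k(b+o(1))$. So the new amplitudes satisfy
$$\alpha_{i,k}'/\alpha_{i,k}=1+s\eps_k\big(b/m_i+o(1)\big).$$
By \eqref{boost},
$$\alpha_{1,k}'U(x\cdot\nu_k\pm\eps_k\rho^{1+\beta},y)=\alpha_{1,k}U(x_n+\eps_k\varphi_k^\pm,y),$$
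where $\varphi_k^\pm\to\xi\cdot x'+br/m_1\pm\rho^{1+\beta}$ uniformly. By \eqref{expand} and \eqref{order}, $g_{1,k}$ lies between these two functions in $B_\rho$ for large $k$. The same argument applies to $g_{2,k}$. So the pair is $\rho^\beta\eps_k$-flat in $B_\rho$ with parameters $(\nu_k,\tau_k')$, a contradiction.

For (b) we argue in the same way, with $b=-\ell$ and $\tau_k'=0$.
\end{proof}

\begin{cor}\label{almost}
Let $(g_1,g_2)$ be as in Theorem \ref{flatthm}. For each $X_0\in F(g_i)\cap\B_{1/4}$ there are $\nu_i(X_0)$ and $\alpha_i(X_0)$ such that, for all $\beta<1/2$ and $\rho\le1/4$,
\begin{equation}\label{decay}
g_i\text{ is $C_\beta\rho^\beta$-flat in $B_\rho(X_0)$, with direction $\nu_i(X_0)$ and amplitude $\alpha_i(X_0)$.}
\end{equation}
The functions $\nu_i$ and $\log\alpha_i$ are $C^{0,\beta}$, and they satisfy \eqref{EL}. In $\B_{1/8}$,
$$\{g_1>0\}=\{x_n>-f_1(x')\},\qquad\{g_2>0\}=\{x_n<f_2(x')\},$$
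where $f_i\in C^{1,\beta}$, $|\nabla f_i|\le C\bar\eps$ and $f_1+f_2\le0$.
\end{cor}

\begin{proof}
Let $X_0\in\B_{1/2}$ be a two-phase point. The pair is $4\bar\eps$-flat in $B_{1/2}(X_0)$. We iterate Lemma \ref{IF}(a) with $\beta=1/4$. By Remark \ref{param} the parameters converge, and with respect to their limits the pair is $C\bar\eps\rho^{1/4}$-flat in $B_\rho(X_0)$. For any other $\beta<1/2$, we restart the iteration at a scale where the flatness is below $\eps_0(\beta)$. This gives \eqref{decay} and the third line of \eqref{EL}.

Let $X_1\in F(g_i)\cap\B_{1/4}$ not be a two-phase point. Let $X_0$ be a closest two-phase point, and $\delta=|X_1-X_0|\le1/4$. For $\rho\ge\delta$, the function $g_i$ is $C\min\{\bar\eps\rho^{1/4},C_\beta\rho^\beta\}$-flat in $B_\rho(X_1)$, with the parameters of $X_0$. Inside $B_\delta(X_1)$ we iterate Lemma \ref{IF}(b) with exponent $1/2$. This gives \eqref{decay} at $X_1$, with $\alpha_i(X_1)=\lambda_i$.

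Comparing \eqref{decay} at two points, at the scale of their distance, shows that $\nu_i$ and $\log\alpha_i$ are $C^{0,\beta}$. All the directions $\nu_i$ are within $C\bar\eps$ of $\pm e_n$, and the flatness is at most $C\bar\eps$ at every scale. Hence the free boundaries are graphs with small slope and with inner normals $\nu_i$.
\end{proof}

\section{The endpoint exponent}\label{s8}

We keep the setting of Corollary \ref{almost}. The branch points are the free boundary points lying over $\p\{f_1+f_2<0\}$. At such a point $\alpha_i=\lambda_i$ for $i=1,2$, by continuity.

In local problems the exponent $1/2$ has been obtained from a monotonicity formula for the Signorini problem \cite{CLS,FV}. We apply the Weiss-type formula of \cite{GP} to the first angular modes of $g_1$ and $g_2$. These are exactly harmonic outside a thin cusp.

\begin{prop}\label{branch}
At every branch point $X_0\in\B_{1/16}$, the pair is $C\rho^{1/2}$-flat in $B_\rho(X_0)$, with parameters $(\nu_1(X_0),0)$, for all $\rho\le\rho_0$. The constants $C$ and $\rho_0$ do not depend on $X_0$.
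\end{prop}

\begin{proof}
After a rigid motion, $X_0=0$ and $\nu_1(0)=e_n$. We keep the notation $f_i$ for the graphs in the new coordinates. Write the amplitude at the point of $F(g_i)$ over $x'$ as $\lambda_ie^{sb_i(x')}$. For every $\beta<1/2$,
\begin{equation}\label{fb}
|f_i|\le C|x'|^{1+\beta},\qquad|\nabla f_i|+|b_i|\le C|x'|^\beta.
\end{equation}
Here and below, constants may depend on $\beta$, and we work in a small fixed neighborhood of the origin. Define
$$\phi_1=\Big[\frac{g_1/\lambda_1-U}{U_n}\Big],$$
and define $\phi_2$ in the same way from $g_2(x',-x_n,y)$. By Lemma \ref{mode}, $\phi_i$ is harmonic in $\{r>|f_i(x')|\}$.

\smallskip
{\it Step 1 - Estimates outside a cusp.} We claim that for every $\beta<1/2$ and $r\ge|x'|^{6/5}$,
\begin{equation}\label{cusp}
|\phi_i-f_i-b_ir|+r\,|\nabla\phi_i-(\nabla f_i,b_i)|+r^2|D^2\phi_i|\le Cr^{1+\beta}.
\end{equation}
We take $i=1$ and drop the index. Fix $(\bar x',\bar r)$ in this region, and let $d=|\bar x'|+\bar r\le2\bar r^{5/6}$. Let $\mathcal A$ be the first order Taylor polynomial of $f$ at $\bar x'$, and let $\bar b=b(\bar x')$. We use \eqref{decay} and \eqref{fb} with an exponent $\gamma\in(1/4,1/2)$.

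Let $X$ be a point whose coordinates $(x',r)$ are within $\bar r/2$ of $(\bar x',\bar r)$. It lies within $C\bar r$ of the free boundary point over $\bar x'$. Applying \eqref{decay} at that point, we get
$$g(X)=\lambda e^{s\bar b}U(t,y),\qquad t=x_n+\mathcal A(x')+O(\bar r^{1+\gamma}+d^{2\gamma}\bar r).$$
By \eqref{boost}, $g(X)=\lambda U(x_n+E,y)$, where
$$E=\mathcal A(x')+\bar br+O(\bar r^{1+\gamma}+d^{1+2\gamma}),\qquad|E|\le Cd^{1+\gamma}.$$
For small $d$ we have $|E|\le r/2$. So \eqref{taylor} gives
$$|\phi-\mathcal A-\bar br|\le C\big(\bar r^{1+\gamma}+d^{2+2\gamma}/\bar r\big)\le C\bar r^{(2+5\gamma)/3}$$
in the ball of radius $\bar r/2$ about $(\bar x',\bar r)$. The last exponent tends to $3/2$ as $\gamma\to1/2$. Interior estimates for harmonic functions now give \eqref{cusp}.

\smallskip
{\it Step 2 - An approximate Signorini solution.} For $Y=(x',t)\in\R^n$ with $t\ge0$, set
$$\Phi=(\Phi_1,\Phi_2),\qquad\Phi_i(Y)=\lambda_i\,\phi_i\big(x',\ t+|Y|^{6/5}\big).$$
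By \eqref{fb} and \eqref{cusp}, for every $\beta<1/2$,
\begin{equation}\label{Phi}
|\Phi|+|Y||\nabla\Phi|\le C|Y|^{1+\beta},\qquad|\Delta\Phi|\le C|Y|^{1/5}t^{\beta-1}.
\end{equation}
On $\{t=0\}$ the same estimates give
\begin{gather*}
\p_t\Phi_i=\lambda_ib_i+O(|x'|^{6\beta/5}),\\
|\Phi_i-\lambda_if_i|+|x'\cdot\nabla\Phi_i-\lambda_ix'\cdot\nabla f_i|\le C|x'|^{1+6\beta/5}.
\end{gather*}

Where $f_1+f_2<0$, we have $b_1=b_2=0$. Where $f_1+f_2=0$, we have $\nabla(f_1+f_2)=0$, and \eqref{EL} gives $\lambda_1^2b_1-\lambda_2^2b_2=O(|x'|^{2\beta})$. So both $\sum_i\lambda_i^2b_if_i$ and $\sum_i\lambda_i^2b_i\,x'\cdot\nabla f_i$ are $O(|x'|^{1+3\beta})$. Taking $\beta=0.49$ and $\eta=1/20$, we obtain
\begin{gather*}
|\Phi\cdot\p_t\Phi|+|(x'\cdot\nabla\Phi)\cdot\p_t\Phi|\le C|x'|^{1+11\beta/5}\le C|x'|^{2+\eta}\quad\text{on }\{t=0\},\\
\int_{E_\rho}\big(|\Phi|+|Y||\nabla\Phi|\big)|\Delta\Phi|\le C\rho^{n+1/5+2\beta}\le C\rho^{n+1+\eta},
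\end{gather*}
where $E_\rho=\{|Y|<\rho,\ t>0\}$.

\smallskip
{\it Step 3 - Growth of the first modes.} Let $S_\rho=\{|Y|=\rho,\ t>0\}$, and define
$$h=\frac1{\rho^{n+2}}\int_{S_\rho}|\Phi|^2,\qquad\mathcal W=\frac1{\rho^{n+1}}\int_{E_\rho}|\nabla\Phi|^2-\frac32h,\qquad v=\frac\rho2h'.$$
By Step 2, the Green and Rellich identities give $v=\mathcal W+O(\rho^\eta)$ and
$$\mathcal W'=\frac2{\rho^{n+1}}\int_{S_\rho}\Big|\p_\rho\Phi-\frac3{2\rho}\Phi\Big|^2+O(\rho^{\eta-1}).$$
Hence, for a large constant $C_1$, the function $\hat{\mathcal W}=\mathcal W+C_1\rho^\eta$ is nondecreasing and $v\le\hat{\mathcal W}$. By Cauchy--Schwarz, $\hat{\mathcal W}'\ge2v^2/(\rho h)$ where $h>0$.

Suppose that $\hat{\mathcal W}(\rho_1)<0$ for some $\rho_1$. On $(0,\rho_1]$ we then have $v\le\hat{\mathcal W}<0$ and $h>0$, so
$$\Big(\frac{\hat{\mathcal W}}h\Big)'\ge\frac2{\rho h^2}\,v\,(v-\hat{\mathcal W})\ge0.$$
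It follows that $\rho h'/h\le2\hat{\mathcal W}/h\le-c$ for some $c>0$. Thus $h\ge c'\rho^{-c}$ near $0$. This contradicts \eqref{Phi}, which gives $h\le C\rho^{2\beta-1}$ for every $\beta<1/2$.

Therefore $\hat{\mathcal W}\ge0$. So $\rho h'\ge-C\rho^\eta$, and $h\le C$. In the cone $\{t\ge|x'|\}$ we have $|\Phi_i-\lambda_i\phi_i|\le C|Y|^{6/5+\beta}$, and we conclude that
\begin{equation}\label{growth}
\int_{\{|x'|\le r\le\rho\}}\phi_i^2\,dx'dr\le C\rho^{n+3}.
\end{equation}

\smallskip
{\it Step 4 - From the first modes to flatness.} Let $\eps(\rho)$ be the least $\eps$ for which the pair is $\eps$-flat in $B_\rho$ with parameters $(e_n,0)$. Fix $\kappa\in(0,1/4)$ with $C\kappa^2<\kappa^{3/2}$, where $C$ is the constant in \eqref{wp}. It suffices to find $K$, independent of the branch point, such that
$$\eps(\kappa\rho)\le\kappa^{1/2}\max\{\eps(\rho),K\rho^{1/2}\}\qquad\text{for all }\rho\le\rho_0.$$
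Indeed, $\eps(\rho)/\rho^{1/2}$ is then bounded, by iteration.

Suppose that this fails for a sequence of branch points, radii $\rho_k$ and constants $K_k\to\infty$. Set $\eps_k=\max\{\eps(\rho_k),K_k\rho_k^{1/2}\}$. Then $\eps_k<\kappa^{-1/2}\eps(\kappa\rho_k)\le C\rho_k^{1/4}$, so $\rho_k\to0$ and $\eps_k\to0$.

The pairs rescaled by $\rho_k$ are $\eps_k$-flat in $B_1$, and Section \ref{s6} applies to them. The limit $p_i$ is the limit of $\phi_i(\rho_k\,\cdot)/(\eps_k\rho_k)$. By \eqref{growth}, these functions have $L^2$ norm at most $C/K_k$ on $\{|x'|\le r\le1/2\}$. So $p_i$ vanishes on an open set, and hence identically.

By Proposition \ref{reg} and \eqref{wp}, $|w_i|\le Cr^2<\kappa^{3/2}$ in $\ov B_\kappa$. Then \eqref{order} gives $\eps(\kappa\rho_k)\le\kappa^{1/2}\eps_k$ for large $k$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{flatthm}]
By the last paragraph of the proof of Corollary \ref{almost}, it is enough to prove \eqref{decay} with $\beta=1/2$ at all free boundary points near the origin. If the origin is not a branch point, then $F(g_1)=F(g_2)$ near it. In this case we iterate Lemma \ref{IF}(a) with $\beta=1/2$.

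Otherwise, let $X_1\in F(g_i)$ be close to the origin, and let $\delta$ be its distance from the set of branch points. By Proposition \ref{branch}, $g_i$ is $C\rho^{1/2}$-flat in $B_\rho(X_1)$ for $\delta/2\le\rho\le\rho_0/2$, with the parameters of a closest branch point. If $X_1$ is a two-phase point, the same holds for the pair.

Suppose that $\delta>0$. The ball $\{|x'-x_1'|<\delta/2\}$ does not meet $\p\{f_1+f_2<0\}$. Hence in $B_{\delta/2}(X_1)$ either $F(g_1)=F(g_2)$ or there are no two-phase points. We iterate Lemma \ref{IF}(a) or (b), respectively, with $\beta=1/2$. By Remark \ref{param}, this gives \eqref{decay} with $\beta=1/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Part 1 is Corollary \ref{triple}. Part 2 follows from Proposition \ref{minvisc}, Lemma \ref{start} and Theorem \ref{flatthm}.

Near a two-phase point, \eqref{decay} gives $g_i\le C\operatorname{dist}(X,F(g_i))^s$. In a ball that does not meet $F(g_i)$, the function $g_i$ is either $a$-harmonic or zero on the thin part. So $G$ is $C^{0,s}$ near two-phase points, by (R). For the same reason it is $C^{0,s}$ away from all the free boundaries.

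Near any remaining point of $F(g_i)$, the other components vanish on the thin space. There a multiple of $g_i$ is a local minimizer of the thin one-phase functional. Such minimizers are $C^{0,s}$ by \cite[Theorem 1.1]{CRS}. By \cite[Theorem 1.1]{EKPSS}, their free boundary is $C^{1,\gamma}$ outside a closed set of dimension at most $n-3$, which is empty for $n=2$ and discrete for $n=3$. Together with part 2, this proves part 3.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Al} M. Allen, Separation of a lower dimensional free boundary in a two-phase problem, \emph{Math. Res. Lett.} 19 (2012).

\bibitem{AP} M. Allen and A. Petrosyan, A two-phase problem with a lower-dimensional free boundary, \emph{Interfaces Free Bound.} 14 (2012).

\bibitem{AC} H. W. Alt and L. A. Caffarelli, Existence and regularity for a minimum problem with free boundary, \emph{J. Reine Angew. Math.} 325 (1981).

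\bibitem{ACF} H. W. Alt, L. A. Caffarelli and A. Friedman, Variational problems with two phases and their free boundaries, \emph{Trans. Amer. Math. Soc.} 282 (1984).

\bibitem{AtC} I. Athanasopoulos and L. A. Caffarelli, Optimal regularity of lower dimensional obstacle problems, \emph{Zap. Nauchn. Sem. POMI} 310 (2004).

\bibitem{BP} G. Barles and B. Perthame, Exit time problems in optimal control and vanishing viscosity method, \emph{SIAM J. Control Optim.} 26 (1988).

\bibitem{Br} F. Brock, Symmetry and monotonicity of solutions to some variational problems in cylinders and annuli, \emph{Electron. J. Differential Equations} (2003), no. 108.

\bibitem{BV} D. Bucur and B. Velichkov, Multiphase shape optimization problems, \emph{SIAM J. Control Optim.} 52 (2014).

\bibitem{CRS} L. A. Caffarelli, J.-M. Roquejoffre and Y. Sire, Variational problems with free boundaries for the fractional Laplacian, \emph{J. Eur. Math. Soc.} 12 (2010).

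\bibitem{CS} L. A. Caffarelli and L. Silvestre, An extension problem related to the fractional Laplacian, \emph{Comm. Partial Differential Equations} 32 (2007).

\bibitem{CLS} H. Chang-Lara and O. Savin, Boundary regularity for the free boundary in the one-phase problem, \emph{Contemp. Math.} 723 (2019).

\bibitem{DPSV} G. De Philippis, L. Spolaor and B. Velichkov, Regularity of the free boundary for the two-phase Bernoulli problem, \emph{Invent. Math.} 225 (2021).

\bibitem{DR} D. De Silva and J.-M. Roquejoffre, Regularity in a one-phase free boundary problem for the fractional Laplacian, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 29 (2012).

\bibitem{DS} D. De Silva and O. Savin, Regularity of Lipschitz free boundaries for the thin one-phase problem, \emph{J. Eur. Math. Soc.} 17 (2015).

\bibitem{DSS} D. De Silva, O. Savin and Y. Sire, A one-phase problem for the fractional Laplacian: regularity of flat free boundaries, \emph{Bull. Inst. Math. Acad. Sin.} 9 (2014).

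\bibitem{DTe} D. De Silva and S. Terracini, Segregated configurations involving the square root of the Laplacian and their free boundaries, arXiv:1810.01932.

\bibitem{DTo} D. De Silva and G. Tortone, A vectorial problem with thin free boundary, arXiv:2010.05782.

\bibitem{EKPSS} M. Engelstein, A. Kauranen, M. Prats, G. Sakellaris and Y. Sire, Minimizers for the thin one-phase free boundary problem, \emph{Comm. Pure Appl. Math.} 74 (2021).

\bibitem{FKJ} E. Fabes, C. Kenig and D. Jerison, Boundary behavior of solutions to degenerate elliptic equations, in \emph{Conference on harmonic analysis in honor of Antoni Zygmund}, Wadsworth, 1983.

\bibitem{FKS} E. Fabes, C. Kenig and R. Serapioni, The local regularity of solutions of degenerate elliptic equations, \emph{Comm. Partial Differential Equations} 7 (1982).

\bibitem{FV} L. Ferreri and B. Velichkov, A one-sided two phase Bernoulli free boundary problem, arXiv:2309.01749.

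\bibitem{GP} N. Garofalo and A. Petrosyan, Some new monotonicity formulas and the singular set in the lower dimensional obstacle problem, \emph{Invent. Math.} 177 (2009).

\bibitem{SV} G. Siclari and B. Velichkov, On a multiphase vectorial Bernoulli free boundary problem, arXiv:2605.19757.

\bibitem{STV1} Y. Sire, S. Terracini and S. Vita, Liouville type theorems and regularity of solutions to degenerate or singular problems part I: even solutions, \emph{Comm. Partial Differential Equations} 46 (2021).

\bibitem{STV2} Y. Sire, S. Terracini and S. Vita, Liouville type theorems and regularity of solutions to degenerate or singular problems part II: odd solutions, \emph{Math. Eng.} 3 (2021).

\bibitem{TTV} S. Terracini, G. Tortone and S. Vita, On $s$-harmonic functions on cones, \emph{Anal. PDE} 11 (2018).

\bibitem{TVZ} S. Terracini, G. Verzini and A. Zilio, Uniform H\"older bounds for strongly competing systems involving the square root of the Laplacian, \emph{J. Eur. Math. Soc.} 18 (2016).

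\bibitem{TZ} G. Tortone and A. Zilio, Regularity results for segregated configurations involving fractional Laplacian, arXiv:1901.01196.

\bibitem{VW} E. V\u{a}rv\u{a}ruc\u{a} and G. S. Weiss, A geometric approach to generalized Stokes conjectures, \emph{Acta Math.} 206 (2011).

\bibitem{W} G. S. Weiss, Partial regularity for a minimum problem with free boundary, \emph{J. Geom. Anal.} 9 (1999).

\end{thebibliography}

\end{document}
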